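\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\cg}{{\mathfrak g}}
\newcommand{\cq}{{\mathfrak q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\debar}{\overline\partial}
\newcommand{\Kur}{\operatorname{Kur}}
\newcommand{\Teich}{\operatorname{Teich}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{lemma}{Lemma}

\title[Universality for moduli of nilmanifolds]{Universality for moduli of complex structures on compact Nilmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M=\Gamma\backslash G$ be a compact nilmanifold. We prove that the space $\CC(\cg)$ of invariant complex structures on $M$ can be any affine scheme over $\Q$, up to a factor $\C^N$ and to the symmetry $J\mapsto -J$. A free involution removes this factor. As a result every affine or projective scheme over $\Q$, nilpotents included, is a union of connected components of a Teichm\"uller space, and the Kuranishi spaces of complex infra-nilmanifolds are exactly the germs of schemes over $\Q$. Finally, by a blow-up, we obtain a compact complex manifold whose Kuranishi space is not algebraic.
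\end{abstract}

\maketitle

\section{Introduction}

Let $M=\Gamma\backslash G$ be a compact nilmanifold of real dimension $2n$. Here $G$ is a simply connected nilpotent Lie group, and the lattice $\Gamma$ determines a rational form $\cg_\Q$ of its Lie algebra $\cg$. We identify an invariant complex structure $J$ on $M$ with its $(0,1)$-space, an $n$-dimensional subalgebra $\cq\subset\cg^\C$ such that $\cq\cap\bar\cq=0$. The $n$-dimensional subalgebras form a closed subscheme of a Grassmannian, defined over $\Q$. The set $\CC(\cg)$ of invariant complex structures is open in it, and is therefore a complex space, possibly non reduced.

Console and Fino \cite{CF} proved that invariant forms compute the Dolbeault cohomology,
\begin{equation}\label{iso}
H^{p,q}_{\debar}(\cg^\C)\cong H^{p,q}_{\debar}(M),
\end{equation}
when $J$ is rational, i.e. preserves $\cg_\Q$, and that this property is open in $\CC(\cg)$. The case of nilpotent complex structures is due to \cite{CFGU}. The general case, which these papers left open, has recently been settled by Hasegawa, Sillari and Tomassini \cite{HST}. By a theorem of Rollenske \cite{Ro1}, \eqref{iso} implies that all small deformations of $J$ are invariant.

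So the deformation theory of $M$ is governed by $\CC(\cg)$, and it remains to understand this space. It has been studied in low dimension \cite{Sa,We2} and for torus bundles \cite{Ca,CaF}. Singular points occur at complex parallelisable structures \cite{Ro2}, and the associated moduli spaces are the subject of \cite{We1}. In this paper we determine how complicated it can be, and draw consequences for compact complex manifolds in general.

We write $\Kur(X)$ for the Kuranishi space of a compact complex manifold $X$, a germ of complex space. The Teichm\"uller space $\Teich(X)$ is the space of all complex structures on the underlying smooth manifold, with the $C^\infty$ topology, modulo diffeomorphisms isotopic to the identity. A {\it complex infra-nilmanifold} is a quotient $\tilde\Gamma\backslash G$, where $\tilde\Gamma$ is a torsion free lattice in $G\rtimes\Phi$ and $\Phi$ is a finite group of automorphisms of $G$ preserving $J$. All schemes are of finite type, and a scheme is denoted by the same letter as its associated complex space.

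The main result is

\begin{thmA}
{\rm (i)} Let $Z$ be an affine or a projective scheme over $\Q$. There is a holomorphic family $(X_z)_{z\in Z}$ of complex structures on a closed manifold $X$, which is the Kuranishi family at each of its points and which maps $Z$ homeomorphically onto an open and closed subset of $\Teich(X)$. Each $X_z$ is a complex infra-nilmanifold with trivial canonical bundle.

{\rm (ii)} A germ of complex space is the Kuranishi space of a complex infra-nilmanifold if and only if it is isomorphic to the germ of a scheme over $\Q$ at a complex point.
\end{thmA}

A scheme over a number field is also a scheme over $\Q$. Hence every connected projective scheme over $\overline\Q$ is a connected component of a Teichm\"uller space, and every singularity defined over $\overline\Q$ is a Kuranishi space.

We derive Theorem A from the following description of $\CC(\cg)$. Here $\overline E$ is the image of $E$ under $J\mapsto -J$.

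\begin{thmB}
Let $Z$ be as in Theorem A. There is a $2$-step nilpotent Lie algebra $\cg$ with a rational structure such that $\CC(\cg)=E\sqcup\overline E$, where
\begin{itemize}
\item[(i)] $E\cong Z\times\C^N$ for some $N$, if $Z$ is affine;
\item[(ii)] $E$ is the disjoint union of a vector bundle over $Z$ and a vector space, if $Z$ is projective.
\end{itemize}
\end{thmB}

In view of Theorem A(ii) one may ask whether the Kuranishi space of every compact complex manifold is algebraic. The answer is negative.

\begin{thmC}
There is a compact complex manifold whose Kuranishi space is not isomorphic to the germ of any scheme over $\C$.
\end{thmC}

The closest earlier result is Vakil's ``Murphy's law'' \cite{Va}: every singularity of finite type over $\Z$ occurs in the deformation space of a smooth projective variety, {\it up to a smooth factor}. That statement is local, and because of the smooth factor it does not produce isolated points of moduli. Indeed the problem of Morrow and Kodaira \cite{MK}, to find a rigid manifold which is not infinitesimally rigid, was solved only later, by Bauer and Pignatelli \cite{BP}. Theorem A is global and has no smooth factor. In particular every fat point over $\overline\Q$ is the Kuranishi space of a rigid manifold. On the other hand our manifolds are not K\"ahler and their dimension grows with $Z$, so we do not improve on \cite{Va} for projective varieties. To our knowledge neither the exact realisation in Theorem A nor an example as in Theorem C was known.

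Some ideas are borrowed. Complex structures on torus bundles are described by isotropy conditions in \cite{Ca}, and our argument for closedness in $\Teich(X)$ is modelled on the one given there for tori. Encoding a projective scheme by subspaces is in the spirit of \cite{Re}. The germ in Theorem C is a variant of an example of Whitney \cite{Wh}. The theorem of \cite{HST} is needed only for the ``only if'' part of Theorem A(ii).

\smallskip

The plan is the following. In Section 2 we find a family of skew forms whose large isotropic subspaces are rigid. In Section 3 we add it to a second, essentially arbitrary, family and classify all the complex structures on the resulting Lie algebra. In Sections 4 and 5 we choose the second family so as to encode $Z$, which gives Theorem B. Section 6 compares $\CC(\cg)$ with the Kuranishi space. Theorems A and C are proved in Sections 7 and 8, and Section 9 contains examples.

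\section{A rigid family of skew forms}

A subspace is {\it isotropic} for a family of bilinear forms if each of them vanishes on it. The conjugate of a form $f$ on a complexified space is $\bar f(x,y)=\overline{f(\bar x,\bar y)}$.

Fix integers
$$
v\geq1,\qquad k>4(v+4),\qquad u\geq k^2,
$$
and put $\ell=u-v$, so that $\ell-1\geq u/2$. Let $V_0=\R^{2u}$ have its standard rational and complex structures, and let $P\subset V_0^\C$ be the $(0,1)$-space. Given a $k$-tuple $f=(f_1,\dots,f_k)$ of skew forms on $V_0^\C$ and $w=(a,b)\in\C^k\oplus\C^k$, set
$$
f_w=\sum a_jf_j+\sum b_j\bar f_j .
$$
We put $F=\C^k\oplus0$ and $\overline F=0\oplus\C^k$.

\begin{lemma}\label{rigid}
There is a $k$-tuple $f$, defined over $\Q(i)$ and vanishing on $P$, with the following properties.
\begin{itemize}
\item[(a)] Let $F'\subset\C^{2k}$ have dimension $k$ and let $L\subset V_0^\C$ have dimension $\ell$. If $L$ is isotropic for all $f_w$, $w\in F'$, then either $F'=F$ and $L\subset P$, or $F'=\overline F$ and $L\subset\overline P$.
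\item[(b)] If $L\subset P$, $\dim L\geq\ell$ and $f(x,L)=0$, then $x\in P$.
\item[(c)] If $\varphi\in\Hom(P,\overline P)$ and $\varepsilon\in\End(\C^k)$ satisfy
$$f(\varphi x,y)+f(x,\varphi y)=\varepsilon\bar f(x,y)\qquad\text{for all }x,y\in P,$$
then $\varphi=0$ and $\varepsilon=0$.
\item[(d)] The $2k$ forms $f_j,\bar f_j$ are linearly independent.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda$ and $\overline\Lambda$ be the spaces of skew forms vanishing on $P$ and on $\overline P$. The pairs $(f,\bar f)$ with $f$ defined over $\Q(i)$ are Zariski dense in $\Lambda^k\times\overline\Lambda{}^k$, being the rational points of a $\Q$-form of this vector space. So for (a) and (c) we may replace $\bar f$ by an independent tuple $g$ and argue for a general pair $(f,g)$. We use the fact that a family of linear subspaces, depending on $\delta$ parameters and each of codimension $>\delta$, misses a general point.

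(a) Let $d$ and $\bar d$ be the codimensions of $L\cap P$ and $L\cap\overline P$ in $L$. By symmetry we may assume $d\leq\bar d$. The restrictions to $L$ of the forms in $\Lambda$ are all the skew forms vanishing on $L\cap P$. They form a space of dimension
$$
\rho(d)=\binom{\ell}{2}-\binom{\ell-d}{2}\geq \frac{d(\ell-1)}2\geq\frac{du}4 .
$$
For $\overline\Lambda$ we get $\rho(\bar d)\geq\rho(d)$.

Choose a basis $w_1,\dots,w_k$ of $F'$ such that $w_1,\dots,w_s$ are independent modulo $\overline F$ and the remaining vectors lie in $\overline F$. The linear map $(f,g)\mapsto(f_{w_j}|_L)_j$ is then block triangular, and its rank is at least
$$s\rho(d)+(k-s)\rho(\bar d)\geq kdu/4.$$
Choosing in turn $F'$, $L\cap P$ and $L$, we see that the pairs $(F',L)$ with given $d$ depend on at most $k^2+u(v+d)+2du$ parameters. For $d\geq1$ this is at most $du(v+4)<kdu/4$. So $d\geq1$ does not occur for general $(f,g)$.

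If $d=0$ and $F'\neq F$, some $w\in F'$ has $b\neq0$. Since $L\cap\overline P=0$, the equation $f_w|_L=0$ imposes $\binom\ell2\geq u^2/8$ conditions. There are at most $k^2+uv\leq u(v+1)<u^2/8$ parameters, so this case does not occur either.

(c) The pairs $(\varphi,\varepsilon)$ with $\varphi$ of rank $d\geq1$ depend on at most $2du+k^2\leq3du$ parameters. As $f_j$ varies in $\Lambda$, the form $f_j(\varphi x,y)+f_j(x,\varphi y)$ runs over all skew forms on $P$ which vanish on $\ker\varphi$. Hence we have at least $kd(u-1)/2>3du$ conditions. If $\varphi=0$ and $\varepsilon\neq0$, a non trivial combination of the $g_j$ vanishes on $P$. This gives $\binom u2>k^2$ conditions.

(b) Suppose $x\notin P$ and take $L'\subset L$ of dimension $\ell-1$. Then $L'+\C x$ is isotropic for $f$, against (a).

(d) Suppose $f_w=0$ with $w\neq0$. By symmetry we may assume $w\notin F$. The span $F'$ of $w$ and of a hyperplane of $F$ then contradicts (a), for any $L\subset P$.
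\end{proof}

\section{Complex structures on a 2-step nilpotent Lie algebra}

By a {\it datum} we mean a real vector space $V_1$ of dimension $2v$ with a rational structure, together with a finite family $f^1$ of skew forms on $V_1^\C$, defined over $\Q(i)$, which has no isotropic subspace of dimension $>v$.

Let $Y$ be the closed subscheme of the Grassmannian which parametrises the $v$-dimensional isotropic subspaces $R$. Let $Y^\circ\subset Y$ be the open subspace where $R\cap\overline R=0$. Since $R$ is maximal among isotropic subspaces,
\begin{equation}\label{max}
R\in Y,\quad f^1(x,R)=0\quad\Longrightarrow\quad x\in R.
\end{equation}

Choose $k$ and $u$ as in Section 2, with $k$ at least the number of forms in $f^1$ and with $u+v$ even. We complete $f^1$ to a $k$-tuple by zeros, and call $f^0$ the tuple of Lemma \ref{rigid}. On $V=V_0\oplus V_1$ let $f=f^0\oplus f^1$ be the orthogonal sum. Regard $W=\C^k$ as a real vector space and define
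$$
\cg=V\oplus W,\qquad [x,y]=f(x,y)\quad(x,y\in V),\qquad W\text{ central}.
$$
This is a rational Lie algebra of dimension $2n$, with $n=u+v+k$. By Lemma \ref{rigid}(d), $[\cg,\cg]=W$. Write $W^\C=W'\oplus W''$ for the decomposition into types $(1,0)$ and $(0,1)$. The components of the complexified bracket in $W'$ and $W''$ are $f$ and $\bar f$.

Let $E\to Y^\circ$ be the vector bundle with fibre $\Hom(P\oplus R,W')$ over $R$. A point $(R,\alpha)$ of $E$ defines the complex structure
$$
\cq=\operatorname{graph}(\alpha)\oplus W'' ,
$$
and in this way $E$ is embedded in $\CC(\cg)$.

\begin{lemma}\label{class}
$\CC(\cg)=E\sqcup\overline E$ as complex spaces.
\end{lemma}

\begin{proof}
{\it The points.} Let $\cq\in\CC(\cg)$. Denote by $\cq_V$ its projection to $V^\C$ and by $F'\subset (W^\C)^*=\C^{2k}$ the annihilator of $\cq\cap W^\C$. From $\cq\cap\bar\cq=0$ we get $\dim F'\geq k$, and so
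$$
\dim\cq_V=u+v+\dim F'-k\geq u+v .
$$
As $\cq$ is a subalgebra, $\cq_V$ is isotropic for all $f_w$, $w\in F'$. The space $L=\cq_V\cap V_0^\C$ has dimension at least $u-v=\ell$. By Lemma \ref{rigid}(a), every $k$-dimensional subspace of $F'$ equals $F$ or $\overline F$, so $\dim F'=k$. After replacing $\cq$ by $\bar\cq$ if necessary, we have $F'=F$ and $L\subset P$.

If $x_0+x_1\in\cq_V$, with $x_j\in V_j^\C$, then $f^0(x_0,L)=0$, and $x_0\in P$ by Lemma \ref{rigid}(b). Thus $\cq_V\subset P\oplus R$, where $R$ is the projection of $\cq_V$ to $V_1^\C$. Since $f^0$ vanishes on $P$, the space $R$ is isotropic for $f^1$, and $\dim R\leq v$. Comparing dimensions gives $\cq_V=P\oplus R$ and $\dim R=v$. Finally $\cq+\bar\cq=\cg^\C$ gives $R\in Y^\circ$. So $\cq\in E$.

\smallskip

{\it The local rings.} Let $\cq=(R,\alpha)\in E$. An automorphism of $\cg^\C$ of the form $x\mapsto x+\beta(x)$, with $\beta\in\Hom(V^\C,W')$, reduces us to the case $\alpha=0$. The subspaces near $\cq$ are then the graphs of linear maps
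$$
P\oplus R\oplus W''\longrightarrow\overline P\oplus\overline R\oplus W'.
$$
We call {\it normal} the following blocks of such a map:
$$
\varphi:P\to\overline P,\quad\psi:P\to\overline R,\quad\chi:R\to\overline P,\quad
\varepsilon:W''\to W',\quad\nu:W''\to\overline P\oplus\overline R .
$$
Once they are set equal to zero, the equations of $\CC(\cg)$ become those of $E$. So we must show that their entries lie in the ideal of $\CC(\cg)$ at $\cq$.

For $x,y\in\cq$ let $\tilde x,\tilde y$ be the corresponding vectors of the graph. Among the equations of $\CC(\cg)$ we have
$$
f(\tilde x,\tilde y)-\varepsilon\bar f(\tilde x,\tilde y)=0,
$$
where $f$ is extended by zero on $W^\C$. We use them for $(x,y)$ in $P\times P$, in $P\times R$ and in $W''\times(P\oplus R)$. These equations vanish identically when the normal blocks do. Hence they have the form $A\xi=0$, where $\xi$ is the column of normal coordinates and $A$ is a matrix of holomorphic functions. It suffices to show that $A$ is injective at the origin, for then it has a holomorphic left inverse nearby.

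The system $A(0)\xi=0$ reads
\begin{align*}
f^0(\varphi x,y)+f^0(x,\varphi y)&=\varepsilon\bar f^0(x,y), && x,y\in P,\\
f^0(x,\chi r)+f^1(\psi x,r)&=0, && x\in P,\ r\in R,\\
f(\nu w,y)&=0, && w\in W'',\ y\in P\oplus R.
\end{align*}
The first line gives $\varphi=0$ and $\varepsilon=0$, by Lemma \ref{rigid}(c). In the second line let $x$ run over $\ker\psi$, which has dimension at least $\ell$. Lemma \ref{rigid}(b) gives $\chi=0$, and then \eqref{max} gives $\psi=0$. The third line gives $\nu=0$, again by Lemma \ref{rigid}(b) and \eqref{max}.

The statement at the points of $\overline E$ follows by conjugation.
\end{proof}

\section{Quadrics and isotropic subspaces}

Let $Q_1,\dots,Q_s$ be rational symmetric bilinear forms on $N=\C^{m+1}$, and let $\widehat Z\subset{\mathbb P}(N)$ be the scheme defined by the associated quadrics. Fix $e\geq2$ and put $T=N\otimes\C^e$. On $T$ we consider the family ${\mathcal F}$ consisting of the following skew forms:
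\begin{itemize}
\item $b\otimes c$, where $b$ runs over a rational basis of the skew forms on $N$, and $c$ over a rational basis of the symmetric forms on $\C^e$;
\item $Q_j\otimes c_0$, where $c_0$ is a fixed non zero rational skew form on $\C^e$.
\end{itemize}

\begin{lemma}\label{quad}
${\mathcal F}$ has no isotropic subspace of dimension $>e$. The map $z\mapsto z\otimes\C^e$ is an isomorphism of $\widehat Z$ onto the scheme of its $e$-dimensional isotropic subspaces.
\end{lemma}

\begin{proof}
Let $S$ be isotropic for the forms $b\otimes c$. Taking $c=\xi^2$, with $\xi\in(\C^e)^*$, we see that the contraction $1\otimes\xi:S\to N$ has rank at most one. In a linear space of maps of rank at most one, the non zero members have either a common kernel or a common image. The contractions together are injective. So in the first case $\dim S\leq1$, and in the second $S\subset z\otimes\C^e$ for some $z\in N$. Since $e\geq2$, we get $\dim S\leq e$, with equality only for $S=z\otimes\C^e$.

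Write $N=\C z\oplus N'$. The subspaces near $z\otimes\C^e$ are the graphs of maps $\varphi:\C^e\to N'\otimes\C^e$. Let $z^*$ be the coordinate along $z$. For $\lambda\in N'^*$ put $\varphi_\lambda=(\lambda\otimes1)\varphi\in\End(\C^e)$. The forms with $b=z^*\wedge\lambda$ give the linear equations
$$
x\cdot\varphi_\lambda y=y\cdot\varphi_\lambda x\quad\text{in }S^2\C^e,\qquad x,y\in\C^e .
$$
They say that every vector is an eigenvector of $\varphi_\lambda$, i.e. that $\varphi_\lambda$ is a scalar. Thus the forms $b\otimes c$ define the reduced scheme ${\mathbb P}(N)$. On it the forms $Q_j\otimes c_0$ give the equations $Q_j(z,z)=0$.
\end{proof}

\section{Proof of Theorem B}

By Lemma \ref{class} we only have to find suitable data. In the affine case we prove a more precise statement, which will be used in Section 8.

\begin{lemma}\label{affine}
Let $Z$ be an affine scheme over $\Q$, and let $\tau$ be an $e\times e$ matrix of regular functions on $Z\otimes\Q(i)$, with $e\geq2$. There is a datum such that
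$$
Y^\circ\cong\{z\in Z\mid\det\operatorname{Im}\tau(z)\neq0\},
$$
by an isomorphism $z\mapsto R_z$ defined over $\Q(i)$. The tautological bundle of $Y^\circ$ is trivial, and there is a rational projection $V_1\to\R^{2e}$ which maps $R_z$ onto $\{(x,\tau(z)x)\mid x\in\C^e\}$.
\end{lemma}

\begin{proof}
Taking monomials as new coordinates, we embed $Z$ in an affine space so that its equations have degree at most $2$ and the entries of $\tau$ have degree at most $1$. We add one further coordinate $z_\infty$, with the equation $z_\infty=0$, and replace $\tau$ by $\tau+z_\infty I$. Homogenising with a coordinate $z_0$, we obtain $\widehat Z\subset{\mathbb P}(N)$ as in Section 4, with $Z=\widehat Z\cap\{z_0\neq0\}$. The entries of $\tau$ become linear forms on $N$.

The map
$$
p:T\to\C^{2e},\qquad p(z\otimes x)=(z_0x,\tau(z)x)
$$
is surjective, thanks to $z_\infty$. Let $K=\ker p$, and choose a splitting $T=\C^{2e}\oplus K$ over $\Q(i)$. Put $V_1=\R^{2e}\oplus K$, with $K$ regarded as a real space. Then $v=e+\dim_\C K$ and
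$$
V_1^\C=\C^{2e}\oplus K\oplus\overline K=T\oplus\overline K .
$$
Let $f^1$ be the family ${\mathcal F}$, extended by zero on $\overline K$.

By Lemma \ref{quad} an isotropic subspace has dimension at most $v$, and the $v$-dimensional ones are the spaces $R_z=(z\otimes\C^e)\oplus\overline K$, $z\in\widehat Z$. This also holds for the scheme structure. Indeed, let $S'$ be a complement of $S=z\otimes\C^e$ in $T$, and write a subspace near $R_z$ as the graph of a map $(\varphi,\kappa):S\oplus\overline K\to S'$. The equations
$$f^1(\kappa y,x+\varphi x)=0,\qquad y\in\overline K,\ x\in S,$$
are linear in $\kappa$, and by \eqref{max} their matrix is injective at $\varphi=0$. So they force $\kappa=0$, and $Y\cong\widehat Z$.

Finally, $R_z+\overline{R_z}=V_1^\C$ if and only if $p(z\otimes\C^e)$ and its conjugate span $\C^{2e}$. This means that $z_0\neq0$ and $\det\operatorname{Im}(\tau(z)/z_0)\neq0$. On the chart $z_0\neq0$ the bundle of the spaces $R_z$ is trivial.
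\end{proof}

For $\tau=iI$ we get $Y^\circ\cong Z$ and $E\cong Z\times\C^{k(u+v)}$. This proves (i). Part (ii) follows from

\begin{lemma}\label{proj}
For every projective scheme $Z$ over $\Q$ there is a datum such that $Y^\circ=Y$ is the disjoint union of $Z$ and of a reduced point.
\end{lemma}

\begin{proof}
After a Veronese embedding, $Z$ is a scheme theoretic intersection of quadrics \cite{Mu}. So we may assume $Z=\widehat Z$, and we take $e=2$. Let $V_1$ be $T$ regarded as a real space. The standard Hermitian product identifies $V_1^\C=T\oplus\overline T$ with $T\oplus T^*$.

The family $f^1$ consists of ${\mathcal F}$, extended by zero on $T^*$, and of the forms
$$
\omega_a((t,\lambda),(t',\lambda'))=\lambda'(at)-\lambda(at'),
$$
where $a$ runs over a rational basis of $\End(\C^2)$, acting on the second factor of $T$. The form $\omega_1$ is non degenerate, so we have a datum.

Let $R$ be a Lagrangian subbundle for $\omega_1$, over any base. It is isotropic for $\omega_a$ if and only if it is stable under $a\oplus a^t$. If this holds for all $a$, then $R$ is stable under the commutators $[a,b]\oplus-[a,b]^t$ as well. Hence it is stable under $c\oplus0$ and $0\oplus c^t$ for all traceless $c$. These operators generate $\End(\C^2)\times\End(\C^{2*})$. So the Lagrangians which are isotropic for all $\omega_a$ are exactly the subbundles
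$$
R=(S\otimes\C^2)\oplus(S^0\otimes\C^{2*}),
$$
where $S\subset N$ is a subbundle and $S^0$ is its annihilator.

Such an $R$ is isotropic for ${\mathcal F}$ if and only if all skew forms and all $Q_j$ vanish on $S$. Thus either $S=0$, or $S$ has rank one and defines a point of $Z$. The conjugate $\overline R$ is obtained by replacing $S$ with its Hermitian orthogonal complement. Therefore $R\cap\overline R=0$ always.
\end{proof}

\section{Kuranishi spaces and invariant forms}

Let $X=\tilde\Gamma\backslash G$ be a complex infra-nilmanifold, with complex structure $\cq$. We may assume that $\tilde\Gamma$ maps onto $\Phi$. Then $X=M/\Phi$, where $M=(\tilde\Gamma\cap G)\backslash G$. The fixed subspace $\CC(\cg)^\Phi$ parametrises a holomorphic family of complex structures on $X$. The fixed subgroup $(G^\C)^\Phi$ of the complexification of $G$ acts on the scheme of $\Phi$-invariant subalgebras.

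We shall use two standard facts on functors of Artin rings (see \cite{GM,Ma}). First, a quasi-isomorphism of differential graded Lie algebras induces an isomorphism of their deformation functors. Secondly, a morphism of deformation functors is smooth if it is surjective on tangent spaces and injective on compatible obstruction spaces.

The next lemma is an equivariant and scheme theoretic form of \cite{Ro1}.

\begin{lemma}\label{kur}
The classifying map $\mu:(\CC(\cg)^\Phi,\cq)\to\Kur(X)$ is smooth, and the kernel of $d\mu$ is the tangent space to the orbit of $\cq$ under $(G^\C)^\Phi$.
\end{lemma}

\begin{proof}
The invariant forms ${\mathcal L}^*=\Lambda^*\cq^*\otimes(\cg^\C/\cq)$ are a subalgebra of the Kodaira--Spencer algebra $A^{0,*}(M,T_M)$. By Engel's theorem the $\cq$-module $\cg^\C/\cq$ has a filtration with trivial quotients. So \eqref{iso} and the five lemma show that the inclusion is a quasi-isomorphism. Taking $\Phi$-invariants, we get a quasi-isomorphism ${\mathcal L}^\Phi\to A^{0,*}(X,T_X)$.

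The Maurer--Cartan equation for an element of $({\mathcal L}^1)^\Phi$ says that its graph is a subalgebra. Hence the Maurer--Cartan functor of ${\mathcal L}^\Phi$ is the formal germ of $\CC(\cg)^\Phi$ at $\cq$. It is smooth over its quotient by the gauge group, which is the deformation functor of $X$. Since $\Kur(X)$ is a hull of this functor, $\mu$ is formally smooth, and so it is smooth. The kernel of $d\mu$ is $\debar({\mathcal L}^0)^\Phi$, which is the tangent space to the orbit.
\end{proof}

For the structures of Section 3 the ideal $W$ is central and $J$-invariant. So they are nilpotent complex structures, and \eqref{iso} holds for them by \cite{CFGU}.

\section{Proof of Theorem A}

Let $\cg$ be the Lie algebra of a datum. Its group is $G=V\times W$, with the product
$$(x,w)(x',w')=(x+x',w+w'+\tfrac12f(x,x')).$$
Choose rational lattices $\Gamma_V\subset V$ and $\Gamma_W\subset W$ with $\frac12f(\Gamma_V,\Gamma_V)\subset\Gamma_W$. Put $\Gamma=\Gamma_V\times\Gamma_W$ and $M=\Gamma\backslash G$.

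For $t\in\frac12\Gamma_W\setminus\Gamma_W$ the map
$$
\sigma(x,w)=(-x,w+t)
$$
induces an involution of $M$. It has no fixed point. Indeed, $\sigma(x,w)=(\gamma,\delta)(x,w)$ gives $\gamma=-2x$, hence $f(\gamma,x)=0$ and $\delta=t\notin\Gamma_W$. Let $X=M/\sigma$.

The linear part of $\sigma$ is the automorphism $s=(-1_V,1_W)$. It acts as $-1$ on the fibres of $E\to Y^\circ$, so its fixed subspace in $E$ is the zero section $Y^\circ$. We denote by $M_R$ and $X_R$ the complex manifolds defined by $\cq_R=P\oplus R\oplus W''$, for $R\in Y^\circ$. Explicitly, $M_R=\Gamma\backslash G^\C/\exp\cq_R$, and this formula defines the holomorphic family over $Y^\circ$.

A non zero invariant $(n,0)$-form on $M_R$ is holomorphic \cite{Sa}, and $\sigma$ multiplies it by $(-1)^{u+v}=1$. So $X_R$ has trivial canonical bundle.

\begin{lemma}\label{teich}
The family $(X_R)$ is the Kuranishi family at each point of $Y^\circ$. It maps $Y^\circ$ homeomorphically onto an open and closed subset of $\Teich(X)$.
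\end{lemma}

\begin{proof}
The fixed subalgebra of $s$ is $W$, which is central. So the orbits in Lemma \ref{kur} are points, and $\mu$ is an isomorphism. Together with Lemma \ref{class} this proves the first statement. By Kuranishi's theorem \cite{Ku}, the continuous map $Y^\circ\to\Teich(X)$ is then open.

\smallskip

{\it The map is injective.} By Nomizu's theorem \cite{No}, $H^1(M,\C)=(V^\C)^*$, and $\sigma$ acts on it as $-1$. For any complex structure on $M$, the closed holomorphic $1$-forms inject into $H^1(M,\C)$, and their image meets its conjugate only in $0$. This is because pluriharmonic functions on $M$ are constant.

On $M_R$ this image contains the annihilator $(P\oplus R)^0$, and so equals it for dimension reasons. A diffeomorphism of $X$ isotopic to the identity lifts to one of $M$ which acts trivially on $H^1$. Therefore $R$ is determined by the class of $X_R$ in $\Teich(X)$.

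\smallskip

{\it The image is closed.} Let $J_i\to J$ be a convergent sequence of complex structures on $X$. Suppose that there are biholomorphisms $h_i:(X,J_i)\to X_{R_i}$ isotopic to the identity. We lift them to $M$, together with the isotopies.

We first claim the following. Let $\theta_i$ be forms on $M$ of type $(1,0)$ for $J_i$, with $d\theta_i$ bounded in $C^\infty$. Assume either that they are closed with bounded cohomology classes, or that they are $\sigma$-invariant. Then they are bounded in $C^\infty$.

Indeed, the symbol of $d$ on $(1,0)$-forms is injective. So for large $i$ we have Sobolev estimates
$$\|\theta_i\|_{r+1}\leq C_r(\|d\theta_i\|_r+\|\theta_i\|_r),$$
with $C_r$ independent of $i$. If $\|\theta_i\|_0$ were unbounded, a subsequence of $\theta_i/\|\theta_i\|_0$ would converge to a non zero closed holomorphic $1$-form on $(M,J)$. In both cases its class would vanish, which is impossible. This proves the claim.

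Since $Y$ is compact, we may assume that $R_i\to R\in Y$. Apply the claim to the forms $h_i^*\alpha_i$, where $\alpha_i\in(P\oplus R_i)^0$ is a convergent sequence. We find that every class in $(P\oplus R)^0$ is represented by a closed holomorphic form on $(M,J)$. Hence $R\cap\overline R=0$, that is $R\in Y^\circ$. Using also the conjugate forms, we see that $h_i^*\alpha$ is bounded in $C^\infty$ for every $\alpha\in(V^\C)^*$.

Let $w_1,\dots,w_k$ be the invariant $1$-forms given by the complex coordinates of $W$. They are $\sigma$-invariant and of type $(1,0)$ on every $M_{R_i}$, and $dw_j=-f_j\in\Lambda^2(V^\C)^*$. By the claim, the forms $h_i^*w_j$ are bounded too. So the pull-back of a whole coframe is bounded, and a subsequence of $(h_i)$ converges in $C^\infty$. The limit is a holomorphic map $h:(M,J)\to M_R$ of degree one, which commutes with $\sigma$.

Choose non zero invariant $(n,0)$-forms $\Omega_i$ on $M_{R_i}$ converging to such a form $\Omega$ on $M_R$. The holomorphic form $h^*\Omega$ is not identically zero, and it is the limit of the nowhere vanishing forms $h_i^*\Omega_i$. If it had zeros, its coefficient in a local holomorphic frame would have positive winding number on the boundary of a small disc transverse to the zero divisor. The same would be true for $h_i^*\Omega_i$ with $i$ large, a contradiction.

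So $h$ is a local biholomorphism of degree one, that is, a biholomorphism. The induced map of $X$ is $C^1$-close to $h_i$ for large $i$, and therefore isotopic to the identity.
\end{proof}

Part (i) of Theorem A follows from Lemma \ref{teich}, applied to the data of Lemma \ref{affine} (with $\tau=iI$) and of Lemma \ref{proj}. The ``if'' part of (ii) is a consequence, since every scheme is locally affine.

Conversely, let $X$ be any complex infra-nilmanifold, and let $G_\Q$ be the rational hull of $\tilde\Gamma\cap G$. The extension $\tilde\Gamma G_\Q$ of $\Phi$ by $G_\Q$ splits, because $G_\Q$ is nilpotent and uniquely divisible. A finite subgroup of $G\rtimes\Phi$ fixes a point of $G$. So, after conjugating $\tilde\Gamma$ by a left translation, we may assume that $\Phi$ preserves $\cg_\Q$. The scheme ${\mathcal S}$ of $\Phi$-invariant $n$-dimensional subalgebras is then defined over $\Q$.

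Let $b$ be the dimension of the orbit ${\mathcal O}$ of $\cq$ under $(G^\C)^\Phi$. By \cite{HST} Lemma \ref{kur} applies, so $({\mathcal S},\cq)\cong\Kur(X)\times(\C^b,0)$, and $\C^b$ is tangent to ${\mathcal O}$. Hence $\Kur(X)$ is the germ cut out on ${\mathcal S}$ by any submanifold of the Grassmannian of codimension $b$ which passes through $\cq$ transversally to ${\mathcal O}$.

Rational affine subspaces of a standard chart are dense among all complex affine subspaces. So one of them, say $\Sigma$, has codimension $b$ and meets ${\mathcal O}$ transversally at some point $\gamma\cq$, with $\gamma\in(G^\C)^\Phi$. Then
$$
\Kur(X)\cong({\mathcal S}\cap\gamma^{-1}\Sigma,\cq)\cong({\mathcal S}\cap\Sigma,\gamma\cq),
$$
and ${\mathcal S}\cap\Sigma$ is a scheme over $\Q$. \qed

\section{Proof of Theorem C}

The idea is to let the moduli of a singularity record the period matrix of a torus, and then to force this torus to be a Jacobian.

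\smallskip

{\it The hyperelliptic locus.} Let $C$ be a hyperelliptic curve of genus $3$, with period matrix $\tau^0$. The period map is an immersion on the hyperelliptic deformations of $C$, because $S^2H^0(K_C)$ maps onto the invariant part of $H^0(K_C^2)$. Its image is a smooth germ ${\mathcal H}$ of dimension $5$ in the $6$-dimensional space of symmetric $3\times3$ matrices.

This germ is Zariski dense. Indeed, by analytic continuation its Zariski closure in the Lagrangian Grassmannian is invariant under the hyperelliptic monodromy group. This group has finite index in $Sp(6,\Z)$ \cite{AC}, so it is Zariski dense in $Sp(6,\C)$, which acts transitively. In particular we can choose $C$ so that no entry of $\tau^0$ is $0$ or $1$.

\smallskip

{\it The manifold.} Let $Z$ be the affine scheme with coordinates $\tau_{ij},x_{ij},y_{ij}$, $1\leq i\leq j\leq3$, and equations
$$
x_{ij}\,y_{ij}\,(x_{ij}-y_{ij})(x_{ij}-\tau_{ij}y_{ij})=0 .
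$$
We apply Lemma \ref{affine} with $e=3$ and with the symmetric matrix $\tau=(\tau_{ij})$. Then we apply Section 7, choosing $\Gamma_V$ so that it projects onto $\Z^6\subset\R^6$.

Near $z^0=(\tau^0,0,0)$ we obtain the Kuranishi family $X_z=M_z/\sigma$, $z\in Z$, of $X=X_{z^0}$. We also obtain holomorphic submersions with connected fibres
$$
\pi:M_z\to A_z=\C^3/(\Z^3+\tau\Z^3),\qquad\pi\circ\sigma=-\pi .
$$
Embed $C$ in its Jacobian $A=A_{z^0}$ by the Abel--Jacobi map based at a Weierstrass point. Then $-1$ induces the hyperelliptic involution of $C$, and
$$D=\pi^{-1}(C)/\sigma$$
is a submanifold of $X$ of codimension $2$. We shall show that the blow-up $\rho:\widehat X\to X$ along $D$ has a non algebraic Kuranishi space.

\smallskip

{\it Its deformations.} Let ${\mathcal D}$ be the germ at $D$ of the relative Douady space of the family $(X_z)$. Since this family is versal, ${\mathcal D}$ is smooth over the deformation functor of the pair $(X,D)$.

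On $\widehat X$ there is an exact sequence
$$0\to T_{\widehat X}\to\rho^*T_X\to\rho^*N_D/{\mathcal O}(-1)\to0,$$
whose last term is supported on the exceptional divisor. It shows that $\rho_*T_{\widehat X}$ is the sheaf of vector fields tangent to $D$, and that the higher direct images vanish. So blowing up identifies the tangent and obstruction spaces of $(X,D)$ with those of $\widehat X$. Therefore
\begin{equation}\label{dou}
{\mathcal D}\cong\Kur(\widehat X)\times(\C^r,0)\qquad\text{for some }r.
\end{equation}

The germ ${\mathcal D}$ is the $\sigma$-fixed part of the relative Douady space of $\pi^{-1}(C)$ in the family $(M_z)$. The normal bundle of $\pi^{-1}(C)$ is $\pi^*N_C$, where $N_C$ is the normal bundle of $C$ in $A$. Since $\pi_*{\mathcal O}={\mathcal O}$, the pull-back $H^j(N_C)\to H^j(\pi^*N_C)$ is bijective for $j=0$ and injective for $j=1$. So taking inverse images identifies ${\mathcal D}$ with the space of deformations of $C$ in the family $(A_z)$ which are invariant under $-1$.

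Consider the exact sequence
$$
0\to H^0(T_A|_C)\to H^0(N_C)\to H^1(T_C)\to H^1(T_A|_C).
$$
The first space is anti-invariant. The last map is the differential of the period map, which is injective on the invariant part. Hence $H^0(N_C)$ has no non zero invariant vector, and ${\mathcal D}\to(Z,z^0)$ is a closed embedding.

An invariant curve in $A_z$ near $C$ is hyperelliptic, and its period matrix is $\tau$. Conversely, each $\tau\in{\mathcal H}$ gives such a curve by the Abel--Jacobi map. Thus the reduction of ${\mathcal D}$ is
$$
B=\{(\tau,x,y)\in Z\mid\tau\in{\mathcal H}\}.
$$

\smallskip

{\it The germ $B$ is not algebraic.} It has $4^6$ branches, one for each choice of a line among the four in every plane $(x_{ij},y_{ij})$. The branches are smooth and their common intersection is ${\mathcal H}$. Take four branches which differ only in the plane $(x_{ij},y_{ij})$. At a point $\tau\in{\mathcal H}$ their tangent spaces belong to a pencil, and in a suitable order their cross ratio is $\tau_{ij}$.

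Suppose that $B$ is the germ of an algebraic variety. Passing to an \'etale neighbourhood \cite{Ar}, we may assume that the branches are smooth algebraic subvarieties. Their intersection is then algebraic of dimension $5$, and the six cross ratios are rational functions on it. So the $\tau_{ij}$ satisfy a non trivial polynomial relation on ${\mathcal H}$. This contradicts the Zariski density of ${\mathcal H}$.

If $\Kur(\widehat X)$ were algebraic, so would be ${\mathcal D}$ by \eqref{dou}, and so would be its reduction $B$. This proves Theorem C. \qed

\section{Examples}

{\it Rigid manifolds.} Let $R$ be a finite dimensional local algebra over $\overline\Q$. By Theorem A there is a compact aspherical complex manifold with trivial canonical bundle whose Kuranishi space is $\operatorname{Spec}(R\otimes\C)$. It is rigid, and it is infinitesimally rigid only if $R=\overline\Q$.

Here $\overline\Q$ cannot be replaced by $\C$, even if all compact complex manifolds are allowed. There are countably many closed smooth manifolds, and on each of them the space of complex structures is separable. So only countably many compact complex manifolds are rigid. But the algebras
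$$\C[x,y]/\bigl((xy(x-y)(x-\lambda y))+(x,y)^5\bigr),\qquad\lambda\in\C,$$
fall into uncountably many isomorphism classes.

\smallskip

{\it Nilmanifolds without rational complex structures.} Apply Theorem B to $Z=\operatorname{Spec}\Q(\sqrt2)$. Then $\CC(\cg)$ consists of four affine spaces. A complex structure is rational exactly when $\cq$ is defined over $\Q(i)$, and by Lemma \ref{affine} such a structure would give a $\Q(i)$-point of $Z$. So $M$ has invariant complex structures, but none of them is rational. In particular the method of \cite{CF}, which deforms rational structures, cannot reach every component of $\CC(\cg)$.

\smallskip

{\it Singularities and topology of $\CC(\cg)$.} By Theorem B and Lemma \ref{kur}, every singularity over $\overline\Q$ occurs, up to a smooth factor, in the Kuranishi space of a $2$-step nilmanifold.

Next let $K$ be a connected finite simplicial complex with $m$ vertices. Define $Z\subset\C^m$ by $\sum z_i=1$ and by $\prod_{i\in I}z_i=0$ for every $I$ which is not a face of $K$. Then $Z$ is the union of the complex affine spans of the simplices of $K$. These are contractible and intersect in the same pattern as the simplices, so $Z$ is homotopy equivalent to $K$. Hence every connected finite complex has the homotopy type of a component of some $\CC(\cg)$, and also of a component of a Teichm\"uller space.

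\end{document}
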